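# Optimal Triangle Packings in Sparse Random Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many edges of the random graph $G(n,p)$ can be covered by edge-disjoint triangles. Degree parity forces about $n/4$ edges to stay uncovered, and it is expected that only linearly many need be left once $p$ is slightly above $n^{-1/2}$. This was known for $p\ge n^{-1/3+\varepsilon}$. We prove it for $p\ge n^{-1/2}\log^C n$, which is best possible up to the logarithmic factor, and throughout the new range we determine the maximum number of triangles exactly. The proof resembles the golfing upgrade of compressed sensing in outline: logarithmically many random batches, each halving the error, turn an approximate decomposition into an exact one. The corrections rest on absorbers that are found by counting.

## 1 Introduction

Many exact structures in combinatorics are built in two stages. A random process produces an approximate solution, and a separate argument removes the error. The first stage is well understood, and it is usually the second that limits what can be proved.

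Triangle decompositions are the basic example. A *packing* in a graph $G$ is a set of edge-disjoint triangles, and its *leave* is the set of uncovered edges. Let $|G|$ be the number of edges, $\mathrm{odd}(G)$ the number of vertices of odd degree, and $\nu(G)$ the largest size of a packing. The leave meets every vertex of odd degree, so
$$\nu(G)\;\le\;\Big\lfloor \frac{|G|-\mathrm{odd}(G)/2}{3}\Big\rfloor. \tag{1.1}$$
How sparse can a random graph be and still attain this bound?

### 1.1 Packing Triangles in Random Graphs

At $p=n^{-1/2}$, a constant fraction of the edges of $G(n,p)$ lie in no triangle. Such edges disappear when $p$ reaches the order $\sqrt{\log n/n}$, and no other obstruction is expected. The problem of finding the density at which a leave of linear size becomes possible goes back to Yuster [Yus07]. Delcourt, Kelly and Postle [DKP24] obtained such a leave for $p\ge n^{-1/3+\varepsilon}$. We show that the correct exponent is $1/2$.

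### 1.2 Upgrading by Halving

Our strategy shares its approximate-to-exact outline with the analysis of compressive principal component pursuit by Wright, Ganesh, Min and Ma [WGMM12], which builds on the golfing scheme of Gross [Gro11]. That work starts from a dual certificate, obtained by any method, that does not yet respect the random measurements. It divides the measurements into logarithmically many batches and spends one batch on each halving of the residual.

Here the residual is the leave of an approximate packing, again obtained by any method. We set aside $O(\log n)$ batches of random triangles. Each batch is re-decomposed together with the current leave so that the leave halves. After the last batch nothing remains.

### 1.3 Absorption by Counting

Informally, the corrections cannot all be local. Two decompositions of one graph glue into a triangulated surface, which has about three edges per vertex, and rooted structures of that density cease to be available below $n^{-1/3}$.

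We use a global correction instead. Above density $n^{-1/2}$ there are far more packings than graphs, so the union of a typical packing has very many decompositions. An entropy bound then forces almost every triangle $xyz$ of the union to occur in one of them. Suppose the original packing covers the edges of $xyz$ by $xay$, $ybz$ and $zcx$. Deleting $xyz$ leaves a decomposable graph, which consists of the other original triangles and the hexagon $xaybzc$. Read backwards, this says that a typical packing can absorb a typical hexagon. Local moves are needed only to convert the leave into typical hexagons, and for that about two edges per vertex suffice.

Section 2 states the main theorem, and Section 3 compares it with earlier work. Section 4 gives the general upgrade. Sections 5 and 6 prove the lemmas it needs, and Section 7 deduces the main theorem.

## 2 Models and Main Results

The random graph $G(n,p)$ has vertex set $[n]$ and contains each pair independently with probability $p$. An event holds *with high probability* (whp) if its probability tends to one as $n\to\infty$.

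**Theorem 2.1 (Optimal Triangle Packing).** *There is an absolute constant $C$ such that, if*
$$n^{-1/2}\log^C n\;\le\; p\;\le\; n^{-1/4},$$
*then whp $G\sim G(n,p)$ satisfies*
$$\nu(G)=\Big\lfloor \frac{|G|-\mathrm{odd}(G)/2}{3}\Big\rfloor ,$$
*and a largest packing leaves $(1/4+o(1))n$ edges uncovered.*

The upper limit on $p$ lies well inside the range of [DKP24], where the leave is shown to have at most $n+O(1)$ edges whp. The two results together give a leave of linear size for every $p\ge n^{-1/2}\log^C n$.

The theorem locates the threshold up to a polylogarithmic factor. It does not reach the expected order $\sqrt{\log n/n}$, and we have not tried to make $C$ small.

**Notation.** We write $\lambda=\log n$ for the natural logarithm, and $n$ is always sufficiently large. Graphs are identified with their edge sets, and $\Delta(H)$ is the maximum degree of $H$. The sum $H+H'$ of multigraphs adds multiplicities. A multigraph is *decomposable* if it is a sum of triangles, and *divisible* if its degrees are even and its number of edges is a multiple of $3$. For a tuple $\omega$ of six distinct vertices, $C(\omega)$ is the hexagon visiting them in order. We fix
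$$C_0=10^6,\qquad \Delta_0=\sqrt n\,\lambda^{C_0},\qquad \gamma=\lambda^{-4},\qquad J=\lceil n\Delta_0\rceil .$$

## 3 Relationship to the Literature

For $p\gg n^{-1/2}$, the nibble method [FR85] gives a packing that leaves $o(|G|)$ edges. We use a version due to Ehard, Glock and Joos [EGJ20]. For a leave of linear size, the best earlier bound known to us is $p\ge n^{-1/3+\varepsilon}$ [DKP24].

The fractional problem has advanced further. Mahabaduge and Simkin [MS25] reached $n^{-4/11+o(1)}$. Joos and Smith [JS26] and Tran [Tra26] treat fractional clique decompositions of random hypergraphs, and the latter determines the threshold. Rounding a fractional decomposition by the nibble gives only an approximate packing, and we do not use these results.

Setting aside a structure that can absorb the final error is standard in design theory. Shrinking the leave in stages is central to iterative absorption [BKLO16], and a single graph that absorbs every divisible leave from a given class is an *omni-absorber* in the terminology of Delcourt and Postle [DP24]. Those constructions rest on explicit absorbers of bounded size. Our absorbers have more than $n^{3/2}$ edges, and the proof gives no efficient way to find their decompositions.

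The principle that a nearly maximal number of perfect matchings forces local flexibility is due to Johansson, Kahn and Vu [JKV08]. The entropy bound we need is that of Linial and Luria [LL13]. Halving an error with successive random batches also drives the proof of the Kahn–Kalai conjecture [PP24]. The results of [JKV08] and [PP24] concern increasing properties, whereas here every added edge must itself be covered. The new ingredients below are the hexagon absorbers of Lemma 5.2, the sparse reduction of Lemma 4.2, and their use in a halving scheme.

## 4 General Packing Upgrades

This section shows that a sparse random graph contains a subgraph that absorbs every divisible leave of small maximum degree. We first describe the three objects involved.

**Pieces and templates.** The leave is corrected one small piece at a time.

**Definition 4.1.** A *piece* is a graph of one of two kinds:

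- (a) a path with six edges;
- (b) an edge-disjoint union of one, two or three cycles, each of length at most six, whose total length is a multiple of $3$.

A nonempty divisible graph $L$ contains at least $|L|/30$ edge-disjoint pieces. To see this, decompose $L$ into cycles. A cycle of length $r\ge7$ contains at least $r/12$ edge-disjoint pieces of kind (a). Among any three shorter cycles, some nonempty subfamily has total length divisible by $3$, so all but at most two of the shorter cycles can be grouped into pieces. The resulting number $h$ of pieces satisfies $|L|\le 18h+12$, and if $h=0$ then $L$ is itself a piece.

There are finitely many isomorphism types of pieces. Hence $L$ contains at least $c_1|L|$ edge-disjoint pieces of one type, for an absolute constant $c_1>0$.

**Lemma 4.2 (Reduction to Hexagons).** *For every piece $P$ there is a graph $F$, with at most $\lambda^3$ edges, on the vertices of $P$ ("roots") and at most $\lambda^3$ further vertices ("new vertices"), with the following properties.*

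- **(T1)** *$F$ is an edge-disjoint union of triangles, called black. Every edge of $F$ has a new end.*
- **(T2)** *$P\cup F$ is an edge-disjoint union of triangles, called white, of at most $\lambda^3$ hexagons on new vertices, and of a graph $Q$. For kind (a), $Q$ is a path with three edges, the same ends as $P$, and new interior vertices. For kind (b), $Q$ is empty.*
- **(T3)** *Suppose a vertex set $S$ contains $v_S$ new vertices and spans $f\ge1$ edges of $F$. Put $\sigma=3$ if $S$ contains no root, $\sigma=0$ if $S$ contains both ends of an edge of $P$, and $\sigma=1$ otherwise. Then*
$$f\le 2v_S-\sigma\qquad\text{or}\qquad \lambda\le f\le 2v_S+f/\lambda .$$

The proof is in Section 6. We fix one such *template* for each type of piece, and number its hexagons. An *embedding* of a template is an injective map from its vertices to $[n]$.

**Absorbers.** The hexagons will be handed to graphs that can accept most hexagons, many times in succession.

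**Definition 4.3.** Let $\mathcal W_0$ be the set of decomposable multigraphs on $[n]$. Let $\mathcal W_{j+1}$ consist of those $H\in\mathcal W_0$ such that $H+C(\omega)\in\mathcal W_j$ for at least $(1-4\gamma)n^6$ tuples $\omega$.

Induction on $j$ shows that $\mathcal W_{j+1}\subseteq\mathcal W_j$, and that
$$H\in\mathcal W_j\ \Longrightarrow\ H+T\in\mathcal W_j\quad\text{for every triangle }T. \tag{4.1}$$

**The reservoir.** The black triangles come from the following random structure. Put
$$\rho=n^{-1/2}\lambda^{7C_0/2},\qquad \alpha=\frac{\lambda^{-15}}{n\rho^2},\qquad t_\ast=\lceil 2\log_2 n\rceil .$$
Fix an order on the vertices of each template. For each *round* $t\in[t_\ast]$ and each template, take the following variables, all mutually independent:

- $\xi_{ab}(x,y)\sim\mathrm{Ber}(\rho)$, for each edge $ab$ of $F$ and each ordered pair of distinct vertices of $[n]$;
- $\zeta_{abc}(x,y,z)\sim\mathrm{Ber}(\alpha)$, for each black triangle $abc$ and each ordered triple of distinct vertices of $[n]$.

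A *candidate* consists of a round, a template, a black triangle $abc$ and a triple $(x,y,z)$ with $\xi_{ab}(x,y)=\xi_{ac}(x,z)=\xi_{bc}(y,z)=1$. Its triangle is $xyz$. It is *chosen* if also $\zeta_{abc}(x,y,z)=1$. A chosen candidate is *isolated* if its triangle shares no edge with that of any other chosen candidate, from any round or template.

An embedding $\varphi$ is *usable in round $t$* if, for every black triangle $abc$, the triple $(\varphi(a),\varphi(b),\varphi(c))$ gives an isolated candidate for that round, template and black triangle.

Let $\Xi$ be the graph of pairs for which some $\xi$ equals one. It has law $G(n,\rho')$ with $\rho'\le2\lambda^5\rho$. Let $\mathcal E$ be the event that $\Delta(\Xi)\le n^{0.8}$ and that every pair lies in the triangles of at most $\lambda^6n\rho^2$ candidates. This event depends only on the variables $\xi$. It holds whp by Chernoff's bound, since the number of candidates through a pair is at most a sum of $6\lambda^5$ variables with law $\mathrm{Bin}(n-2,\rho^2)$.

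**Theorem 4.4 (Packing Upgrade).** *Let $p_0=n^{-1/2}\lambda^{4C_0}$, and let $\Gamma_0$ be a fixed graph with $\Delta(\Gamma_0)\le\sqrt n$. Then whp, uniformly in $\Gamma_0$, there is a graph $A\subseteq G(n,p_0)\setminus\Gamma_0$ with the following property. For every divisible graph $L$ on $[n]$ that is edge-disjoint from $A$ and has $\Delta(L)\le\Delta_0/25$, the graph $A\cup L$ is decomposable.*

**Remark 4.5.** In [WGMM12] each batch is independent of the residual it corrects. Here the leave may depend on all of $A$. Separate batches still help: when the leave has about $\ell$ edges, everything relevant to the current batch can be described with $O(\lambda^5\ell)$ bits, so a union bound can replace independence.

***Proof of Theorem 4.4.*** We use Lemmas 5.2 and 5.3, which are proved in the next section.

**(i) Constructing $A$.** Let $p_1=n^{-1/2}\lambda^{C_0+16}$. By Lemma 5.2, whp $G(n,p_1)\setminus\Gamma_0$ contains edge-disjoint graphs $H_{t,i}\in\mathcal W_J$, for $t\le t_\ast$ and $i\le\lambda^3$. Let $\Gamma$ be their union with $\Gamma_0$. Whp $\Delta(\Gamma)\le n^{0.8}$.

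Condition on these graphs and generate the reservoir independently. Let $A$ be the union of the $H_{t,i}$ and of those triangles of isolated candidates that are edge-disjoint from $\Gamma$. Since $p_1+\rho'\le p_0$, we can couple so that $A\subseteq G(n,p_0)$.

**(ii) States.** Put $\ell_t=2^{-t}n^2$. A *state* of round $t$ is a graph $L$ together with a list of $s$ embeddings, where $s\le\ell_t$ and $s<J$. Let $Y$ be the union of the graphs $\varphi(F)$ over the list. Let $H'_{t,i}$ be $H_{t,i}$ plus the images of the $i$-th hexagons of the listed embeddings. The state is *admissible* if $L$ is divisible and
$$\ell_t<|L|\le\min\{2\ell_t,\ n\Delta_0/50\},\quad \Delta(L)\le\Delta_0,\quad \Delta(Y)\le n^{0.8},\quad H'_{t,i}\in\mathcal W_{J-s}\ \text{for all }i.$$
There are at most $\exp(\lambda^5\ell_t)$ admissible states, and none unless $\ell_t\ge1$.

An embedding $\varphi$ is *legal* for such a state if $\varphi(P)\subseteq L$ and:

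1. $\varphi(F)$ is edge-disjoint from $\Gamma\cup Y$;
2. the interior vertices of $\varphi(Q)$ have degree at most $\Delta_0-2$ in $L$;
3. for each $i$, adding the image of the $i$-th hexagon, if there is one, to $H'_{t,i}$ gives a member of $\mathcal W_{J-s-1}$.

None of these definitions involves the reservoir.

**(iii) A correction is always available.** Fix an admissible state. Choose $h\ge c_1\ell_t$ edge-disjoint pieces of one type $P$ in $L$, with an isomorphism from $P$ to each. If the template has $v$ new vertices, these maps have $hn^v$ extensions in all. We bound the fraction that are not legal embeddings.

- A fraction $O(\lambda^6/n)$ are not injective.
- By (T1), a fraction at most $2\lambda^3n^{-0.2}$ violate condition 1.
- At most $2|L|/(\Delta_0-2)\le n/20$ vertices have degree above $\Delta_0-2$, so a fraction at most $1/10$ violate condition 2.
- Each hexagon has six new vertices, so a fraction at most $4\gamma\lambda^3$ violate condition 3.

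At least $\frac34hn^v$ legal embeddings remain. By Lemma 5.3, the probability that $\mathcal E$ holds and none of them is usable in round $t$ is at most $\exp(-c_1\lambda^6\ell_t)$. Sum over states and rounds. Whp $\mathcal E$ holds and every admissible state has a legal embedding that is usable in its round. We assume this from now on.

**(iv) Driving $L$ to zero.** Let $L$ be as in the theorem. We maintain a partition of the original graph $A\cup L$ into the current leave, the current absorbers, the unused reservoir triangles, and a set of finished triangles. Round $t$ starts with an empty list and $|L|\le2\ell_t$, and continues while $|L|>\ell_t$.

In one step, take a legal usable embedding $\varphi$. By condition 1 and isolation, its black triangles are unused reservoir triangles of $A$. Repartition $\varphi(P\cup F)$ according to (T2). The white triangles are finished, the $i$-th hexagon joins the $i$-th absorber of the round, and $\varphi(Q)$ replaces $\varphi(P)$ in $L$. Append $\varphi$ to the list.

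The leave stays divisible and loses at least three edges. Hence round $t$ has at most $\ell_t$ steps, and there are fewer than $J$ steps in all. Conditions 2 and 3 preserve the requirements on $\Delta(L)$ and on the absorbers, and $Y\subseteq\Xi$. So the state remains admissible until the round ends.

After round $t_\ast$ we have $|L|\le1$, so $L$ is empty. Every absorber is a simple graph in $\mathcal W_0$, and all other edges lie in finished or unused triangles. This gives a decomposition. ∎

## 5 Key Probabilistic Lemmas

We need one lemma to supply the absorbers and one to supply usable embeddings. The first rests on the following form of the Linial–Luria bound, whose standard proof is in Appendix A.

**Lemma 5.1.** *Let $H$ be a graph with $3m$ edges, and let $\mathcal T$ be a set of $xm>0$ of its triangles. Then $H$ has at most $\exp(m\,g(x))$ decompositions into members of $\mathcal T$, where*
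$$g(x)=\int_0^1\log(1+xs^2)\,ds\;\le\;\log(1+x)-2+\frac{\pi}{\sqrt x}.$$

**Lemma 5.2 (Hexagon Absorbers).** *Let $p_1=n^{-1/2}\lambda^{C_0+16}$ and $\Delta(\Gamma_0)\le\sqrt n$. Whp $G(n,p_1)\setminus\Gamma_0$ contains $\lfloor\lambda^5\rfloor$ edge-disjoint members of $\mathcal W_J$.*

*Proof.* For a simple graph $H$, let $Z(H)$ be its number of triangle decompositions. Put
$$u_m=\frac{(n^3/6)^m}{m!},\qquad d=d(m)=\frac{36m^2}{n^3},\qquad m_0=\frac{2n^{3/2}}{\gamma}.$$
Define $y_j(m)$ so that exactly $y_j(m)u_m$ packings of $m$ triangles in $K_n$ have their union outside $\mathcal W_j$. Then $y_j(m)\le1$ and $y_0(m)=0$. In (i) and (ii) we assume $m>m_0$, so that $\sqrt d\ge12/\gamma$.

**(i) Many triangles extend to decompositions.** Call a graph $H$ with $3m$ edges *rich* if $Z(H)\ge(de^{-2-\gamma})^m$. Since $(3m)!/m!\ge(27m^2/e^2)^m$, the number of packings of size $m$ whose union is not rich is at most
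$$(de^{-2-\gamma})^m\,\frac{(n^2/2)^{3m}}{(3m)!}\;\le\;e^{-\gamma m}u_m. \tag{5.1}$$

Let $H$ be rich. Call a triangle $T\subseteq H$ *likely* if $Z(H\setminus T)\ge n^{-3}Z(H)$. At least half of the decompositions of $H$ use only likely triangles. If there are $xm$ likely triangles, Lemma 5.1 therefore gives
$$g(x)\;\ge\;\log d-2-\gamma-\frac{\log2}{m}\;>\;\log d-2-\frac{3\gamma}2 .$$
On the other hand,
$$g\big((1-2\gamma)d+1\big)\;\le\;\log d-2-2\gamma+\frac2d+\pi\sqrt{\frac2d}\;\le\;\log d-2-\frac{3\gamma}2 .$$
Since $g$ is increasing, $x>(1-2\gamma)d+1$. Thus at least $(1-2\gamma)dm$ likely triangles lie outside any given decomposition of $H$.

**(ii) A double count.** Consider the pairs $(\mathcal A,(x,y,z))$ such that:

- $\mathcal A$ is a packing of size $m$ whose union $H$ is rich and is not in $\mathcal W_{j+1}$;
- $T=xyz$ is a likely triangle of $H$ that is not in $\mathcal A$.

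By (i), their number is at least
$$6(1-2\gamma)\,dm\,\big(y_{j+1}(m)-e^{-\gamma m}\big)u_m. \tag{5.2}$$

Given such a pair, let $xay$, $ybz$, $zcx$ be the members of $\mathcal A$ covering the edges of $T$. The entries of $\omega=(x,a,y,b,z,c)$ are distinct, because $T\notin\mathcal A$ and $\mathcal A$ is edge-disjoint. Delete these three triangles to obtain a packing $\mathcal A'$ with union $H'$. Then
$$H'+C(\omega)=H\setminus T .$$
The pair is determined by $(\mathcal A',\omega)$, and $H'\notin\mathcal W_{j+1}$ by (4.1).

First count the pairs with $H\setminus T\in\mathcal W_j$. As $H'\in\mathcal W_0\setminus\mathcal W_{j+1}$, each $\mathcal A'$ allows at most $(1-4\gamma)n^6$ tuples $\omega$. So there are at most
$$(1-4\gamma)\,n^6\,y_{j+1}(m-3)\,u_{m-3} \tag{5.3}$$
such pairs.

Now count the pairs with $H\setminus T\notin\mathcal W_j$. Given $H\setminus T$ and one of the at most $n^3$ triples $(x,y,z)$, the number of choices for $\mathcal A$ is at most $Z(H)\le n^3Z(H\setminus T)$. Summing over $H\setminus T$ gives at most
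$$n^6\,y_j(m-1)\,u_{m-1} \tag{5.4}$$
such pairs.

We have $n^6u_{m-3}\le6dm\,u_m$ and $n^6u_{m-1}=6mn^3u_m$. Comparing (5.2) with the sum of (5.3) and (5.4) yields
$$y_{j+1}(m)\;\le\;(1-2\gamma)\,y_{j+1}(m-3)+n^3\,y_j(m-1)+e^{-\gamma m}. \tag{5.5}$$

**(iii) Solving the recursion.** For all $j,m\ge0$,
$$y_j(m)\;\le\;n^{4j}\exp\big(-\gamma(m-m_0)/3\big).$$
This is trivial if $j=0$ or $m\le m_0$. Otherwise it follows from (5.5) by induction, since $(1-2\gamma)e^{\gamma}+e^{\gamma/3}/n+n^{-4}\le1$.

Take $m=\lceil n^{3/2}\lambda^{C_0+6}\rceil$. Then $m_0=o(m)$ and $J\lambda=o(\gamma m)$, so $y_J(m)\le e^{-\gamma m/4}$.

**(iv) Passing to $G(n,p_1)$.** By Markov's inequality, whp $G(n,p_1)$ contains at most $e^{-\gamma m/8}u_mp_1^{3m}$ packings of size $m$ whose union is outside $\mathcal W_J$. By Chernoff bounds for the number of edges and for the codegrees, whp it has at least $(1-\gamma/50)n^3p_1^3/6$ triangles, and every pair lies in at most $2np_1^2$ of them. Any $4\lambda^5m$ pairs then lie in only $o(\gamma n^3p_1^3)$ triangles.

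Suppose fewer than $\lfloor\lambda^5\rfloor$ absorbers have been selected. Choosing triangles one at a time gives at least $(1-\gamma/20)^mu_mp_1^{3m}$ packings of size $m$ that avoid $\Gamma_0$ and those absorbers. This exceeds $e^{-\gamma m/8}u_mp_1^{3m}$, so one of them has its union in $\mathcal W_J$. ∎

**Lemma 5.3 (Usable Embeddings).** *Fix a round $t$ and a template for $P$ with $v$ new vertices. Let $\psi_1,\dots,\psi_h:V(P)\to[n]$ be injective maps such that the graphs $\psi_i(P)$ are edge-disjoint and their union has maximum degree at most $\Delta_0$. Let $\mathcal G$ be a fixed set of at least $\frac34hn^v$ embeddings, each extending some $\psi_i$. Then*
$$\mathbb P\big[\mathcal E\text{ holds and no member of }\mathcal G\text{ is usable in round }t\big]\;\le\;\exp(-\lambda^6h).$$

*Proof.* Call $\varphi$ *present* if all its black triangles give chosen candidates of round $t$. This has probability $q=(\rho\alpha^{1/3})^{|F|}$. Write $\rho\alpha^{1/3}=Bn^{-1/2}$, so that $B=\lambda^{7C_0/6-5}\ge\lambda^{C_0+16}$. Put $K=\lambda^{12}$.

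**(i) Overlaps.** Write $\varphi'\sim\varphi$ if the two embeddings share a variable, including the case $\varphi'=\varphi$. We claim that for each $\varphi\in\mathcal G$,
$$\sum_{\varphi'\in\mathcal G,\ \varphi'\sim\varphi}\mathbb P[\varphi'\text{ present}\mid\varphi\text{ present}]\;\le\;\frac{n^vq}{K}. \tag{5.6}$$

The variable of an edge is shared exactly when the two maps agree at both of its ends. Let $S$ be the set of ends of the $f\ge1$ shared edges. Then $S$ spans exactly these edges, and at most $f/3$ variables $\zeta$ are shared.

Let $h_S$ be the number of maps $\psi_i$ that agree with $\varphi$ on the roots in $S$. The contribution of $S$ to the sum is at most
$$h_S\,n^{v-v_S}\,q\,(\rho\alpha^{1/3})^{-f}\;=\;n^vq\cdot h_S\,n^{f/2-v_S}B^{-f}.$$
Always $h_S\le n\Delta_0$. By edge-disjointness, $h_S\le\Delta_0$ if $S$ contains a root, and $h_S\le1$ if $S$ contains both ends of an edge of $P$.

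In the first alternative of (T3), this gives $h_Sn^{f/2-v_S}\le\lambda^{C_0}$. In the second, $h_Sn^{f/2-v_S}\le n^2e^{f/2}\le e^{3f}$. There are at most $\lambda^{3f}$ choices of $f$ edges, and
$$\lambda^{C_0}\sum_{f\ge1}\big(e^3\lambda^3/B\big)^f\;\le\;\lambda^{-12}.$$
This proves (5.6). The term $\varphi'=\varphi$ also shows that $n^vq\ge K$.

**(ii) Many disjoint embeddings.** For this proof only, retain each member of $\mathcal G$ independently with probability $K/(n^vq)$. Call an embedding *active* if it is present and retained. This has probability $Kn^{-v}$.

Fix a graph $Y$ with $\Delta(Y)\le n^{0.8}$. By (T1), at least $hn^v/2$ members of $\mathcal G$ have $\varphi(F)\cap Y=\emptyset$. The number $X$ of active ones has mean $\mu\ge Kh/2$.

Janson's inequality [JŁR00, Theorem 2.14] gives $\mathbb P[X=0]\le\exp(-\mu^2/2\bar\Delta)$. Here $\bar\Delta$ is the sum of the joint probabilities over ordered pairs that share a variable, diagonal included. By (5.6), $\bar\Delta\le2\mu$, so $\mathbb P[X=0]\le e^{-Kh/8}$.

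There are at most $\exp(2\lambda^{11}h)$ graphs $Y$ with at most $\lambda^{10}h$ edges. Outside an event of probability $e^{-\lambda^{11}h}$, each of them with $\Delta(Y)\le n^{0.8}$ is avoided by an active embedding. On $\mathcal E$ we can then greedily select $s=\lceil\lambda^7h\rceil$ active embeddings whose graphs $\varphi(F)\subseteq\Xi$ are edge-disjoint.

**(iii) Conflicts.** Suppose none of the selected embeddings is usable. Then each has a *spoiler*: a chosen candidate, not one of its own, whose triangle shares an edge with $\varphi(F)$. By edge-disjointness, a spoiler belongs to none of the selected embeddings, and it spoils at most three of them. So $s'=\lceil s/3\rceil$ of them have distinct spoilers.

Fix $s'$ edge-disjoint embeddings. They are all active with probability $(Kn^{-v})^{s'}$. Condition on this, and on values of all the variables $\xi$ for which $\mathcal E$ holds. Each embedding has at most $\lambda^9n\rho^2$ possible spoilers, and these are chosen independently with probability $\alpha$. Distinct spoilers therefore exist with conditional probability at most $\lambda^{-6s'}$. Summing over sets of embeddings gives at most
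$$\frac{(Kh\lambda^{-6})^{s'}}{s'!}\;\le\;\Big(\frac{3e}{\lambda}\Big)^{s'}\;\le\;e^{-\lambda^7h/3}.$$
Adding the failure probability from (ii) completes the proof. ∎

## 6 Proof of Lemma 4.2: Reduction to Hexagons

Let $k$ be an odd integer in $[\lambda,\lambda+2]$. We assemble $F$ from two kinds of blocks, each attached to vertices that already exist.

A *link* between distinct vertices $x,y$ has new vertices $z_1,z_2,c_1,c_2,c_3$ and black triangles $xc_1z_1$, $z_1c_2z_2$, $z_2c_3y$.

A *chain* from $x$ to $y\ne x$ has *anchors* $u_1,\dots,u_k\notin\{x,y\}$, which need not be distinct. Its new vertices are the *spine* $a_1,b_1,\dots,a_k,b_k$ and $c_1,\dots,c_{k+1}$. With $b_0=x$ and $a_{k+1}=y$, its black triangles are
$$b_{i-1}c_ia_i\quad(1\le i\le k+1),\qquad a_ib_iu_i\quad(1\le i\le k).$$

The triangles of a block are edge-disjoint, and each of their edges contains a vertex created by that block. So (T1) holds for any sequence of blocks.

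**(i) Forming a closed trail.** For kind (a), add a link between the ends $x,y$ of $P$ and set aside $Q=xz_1z_2y$. The remaining edges form a cycle of length $12$.

For kind (b), join the components of $P$ by at most two links between roots. The result is connected and has even degrees.

In both cases the edges not set aside form a closed trail whose length is a multiple of $3$ and at most $36$.

**(ii) Moving off the roots.** Process the vertex occurrences of this trail one at a time. Let $u$ be the current one, and let $x,y$ be its neighbours along the current trail. They are distinct, since the graph is simple.

Add a chain from $x$ to $y$ with every anchor equal to $u$. Set aside the white triangles $ub_{i-1}a_i$ for $1\le i\le k+1$. These use the trail edges $xu,uy$, all chain edges at $u$, and the edges $b_{i-1}a_i$. The other chain edges form the path
$$x,\ c_1,a_1,b_1,\ c_2,a_2,b_2,\ \dots,\ c_k,a_k,b_k,\ c_{k+1},\ y,$$
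which replaces $x,u,y$ and lengthens the trail by $3k$.

Once every original occurrence has been processed, the trail is a cycle on distinct new vertices. Its length is $O(k)$ and is a multiple of $3$.

**(iii) Shortening the cycle.** While the cycle has length at least $9$, take consecutive vertices $x_0,\dots,x_6$. Add a chain from $x_3$ to $x_0$, with $u_i=x_6$ for odd $i$ and $u_i=x_2$ for even $i$. Put $a_0=x_4$ and $b_{-1}=x_5$, and recall that $b_0=x_3$. For $i=1,\dots,k$, set aside the hexagon
$$(b_{i-1},\ a_{i-1},\ b_{i-2},\ u_i,\ a_i,\ c_i).$$
Doing so replaces the path $b_{i-1},a_{i-1},b_{i-2},u_i$ of the cycle by $b_{i-1},a_i,b_i,u_i$.

Since $k$ is odd, the segment from $x_0$ to $x_6$ is now $x_0,x_1,x_2,b_{k-1},a_k,b_k,x_6$, and only the black triangle $b_kc_{k+1}x_0$ is untouched. Set aside the hexagon
$$(x_0,\ x_1,\ x_2,\ b_{k-1},\ a_k,\ b_k).$$
The segment becomes $x_0,c_{k+1},b_k,x_6$, so the cycle is shorter by three.

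When the length reaches six, set the cycle aside as the last hexagon. This proves (T2). We have used $O(k)$ chains, so the numbers of new vertices, edges and hexagons are $O(k^2)\le\lambda^3$.

**(iv) Sparsity.** Given $S$, let $w$ be the number of chains whose whole spine lies in $S$. Order $S$ by listing the roots first and then the blocks in order of creation. Within a block, use the following order.

- In a link, use $z_1,z_2,c_1,c_2,c_3$.
- In a chain with a spine vertex outside $S$, fix one such vertex. List the spine vertices before it in forward order, then those after it in reverse order, then the $c_i$.
- In any other chain, list the spine in forward order, then the $c_i$.

Every new vertex has at most two earlier neighbours in $S$, except that $b_k$ may have three in the last case. Hence $f\le2v_S+w$.

If $w\ge1$, the full spines alone give $f\ge(2k-1)w\ge\lambda w$. The second alternative of (T3) follows.

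Suppose $w=0$, so that $f\le2v_S$. If $S$ has no root, its first two vertices contribute at most one edge, and $f\le2v_S-3$.

It remains to treat $\sigma=1$. The only new vertices that can have two root neighbours are the vertices $a_1$ and $b_k$ of the chains in (ii). The two roots are then joined by an edge of the trail, which by (T1) is an edge of $P$. So if $S$ does not contain both ends of an edge of $P$, its first new vertex has at most one earlier neighbour, and $f\le2v_S-1$. ∎

## 7 Proof of Theorem 2.1: Optimal Triangle Packing

To apply Theorem 4.4 we need an approximate packing whose leave has small maximum degree. The following consequence of the nibble provides one. It is proved in Appendix B.

**Proposition 7.1 (Approximate Packing).** *Let $\Delta_0/n\le r\le n^{-1/4}$. Let $\Gamma$ be a fixed graph with $\Delta(\Gamma)\le n^{0.8}$, in which any two vertices have at most $2\sqrt n$ common neighbours. Let $L\subseteq\Gamma$ satisfy $\Delta(L)\le nr/10$. With probability at least $1-1/n$, the graph $L\cup(G(n,r)\setminus\Gamma)$ has a packing whose leave has maximum degree at most $nr/100$.*

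***Proof of Theorem 2.1.*** Take $C=4C_0+1$. Put $r_i=2^{-i}p$ for $2\le i\le I$, where $I$ is chosen so that $\Delta_0\le nr_I<2\Delta_0$. Define $r_1$ by
$$1-p=(1-n^{-2/3})(1-p_0)\prod_{i=1}^I(1-r_i).$$
Then $p/3\le r_1\le p$. We may write
$$G=\Gamma_0\cup G_0\cup G_1\cup\dots\cup G_I,$$
with independent layers $\Gamma_0\sim G(n,n^{-2/3})$, $G_0\sim G(n,p_0)$ and $G_i\sim G(n,r_i)$.

Whp $\Delta(\Gamma_0)\le\sqrt n$ and $\Delta(G_0)\le2np_0$. Also, whp $G$ satisfies the two conditions imposed on $\Gamma$ in Proposition 7.1, and then so do all its subgraphs.

**(i) An approximate packing.** Expose $\Gamma_0$ and $G_0$, and let $A\subseteq G_0\setminus\Gamma_0$ be given by Theorem 4.4. Put $L_0=G_0\setminus(A\cup\Gamma_0)$, so that $\Delta(L_0)\le nr_1/10$.

For $i=1,\dots,I$, expose $G_i$ and apply Proposition 7.1 with $L=L_{i-1}$, taking $\Gamma$ to be the union of all earlier layers. Let $L_i$ be the new leave. For $i<I$ we have $\Delta(L_i)\le nr_i/100\le nr_{i+1}/10$, so the process can continue.

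Since $I=O(\lambda)$, whp every step succeeds. Then $G$ is the edge-disjoint union of $A$, $\Gamma_0$, $L_I$ and a set of triangles, and $\Delta(L_I)\le\Delta_0/50$.

**(ii) Correcting divisibility.** Let $O$ be the set of odd-degree vertices of $G$. Condition on $\Gamma_0$, with $\Delta(\Gamma_0)\le\sqrt n$. The other pairs are edges independently, with some probability $p'\in[p/2,p]$.

If $X\subseteq[n]$ and $1\le|X|\le n/2$, at least $|X|n/3$ of these pairs cross from $X$ to its complement. The parity of $|O\cap X|$ is that of the number of crossing edges. Therefore
$$\big|\mathbb E(-1)^{|O\cap X|}\big|\;\le\;(1-2p')^{|X|n/3}\;\le\;e^{-pn|X|/3}.$$
These bounds sum to $o(1)$. By Fourier inversion on the group of even-size subsets of $[n]$, the conditional law of $O$ is within $o(1)$ of uniform in total variation. For statements about the pair $(O,\Gamma_0)$, we may therefore treat $O$ as uniform and independent of $\Gamma_0$. In particular, whp $|O|=(1/2+o(1))n$.

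We claim that whp, for each $j\in\{0,1,2\}$, the graph $\Gamma_0$ has a subgraph $M_j$ with $|O|/2+j$ edges whose set of odd-degree vertices is $O$. Recall that $G(N,r)$ has a perfect matching whp when $N$ is even and $Nr/\log N\to\infty$ [JŁR00, Chapter 4]. For $j=0$, take a perfect matching of $O$. For $j=1,2$, first expose the pairs not contained in $O$, and find a path with $j+1$ edges that meets $O$ exactly in its ends. Then add a perfect matching of the rest of $O$.

Choose $j$ so that $|G|-|M_j|$ is a multiple of $3$. Then $G\setminus M_j$ is divisible.

**(iii) Upgrade to a decomposition.** Put $L=(L_I\cup\Gamma_0)\setminus M_j$. It is obtained from $G\setminus M_j$ by deleting edge-disjoint triangles and the decomposable graph $A$, so it is divisible. Also
$$\Delta(L)\le\Delta_0/50+\sqrt n\le\Delta_0/25 .$$
By Theorem 4.4, $A\cup L$ is decomposable. Hence so is $G\setminus M_j$, and
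$$\nu(G)\;\ge\;\frac{|G|-|O|/2-j}{3}\;=\;\Big\lfloor\frac{|G|-|O|/2}{3}\Big\rfloor .$$
This matches (1.1), and the leave $M_j$ has $(1/4+o(1))n$ edges. ∎

## References

[BKLO16] B. Barber, D. Kühn, A. Lo and D. Osthus. Edge-decompositions of graphs with high minimum degree. *Adv. Math.* 288 (2016), 337–385.

[DKP24] M. Delcourt, T. Kelly and L. Postle. Clique decompositions in random graphs via refined absorption. arXiv:2402.17857, 2024.

[DP24] M. Delcourt and L. Postle. Refined absorption: a new proof of the existence conjecture. arXiv:2402.17855, 2024.

[EGJ20] S. Ehard, S. Glock and F. Joos. Pseudorandom hypergraph matchings. *Combin. Probab. Comput.* 29 (2020), 868–885.

[FR85] P. Frankl and V. Rödl. Near perfect coverings in graphs and hypergraphs. *European J. Combin.* 6 (1985), 317–326.

[Gro11] D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inform. Theory* 57 (2011), 1548–1566.

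[JKV08] A. Johansson, J. Kahn and V. Vu. Factors in random graphs. *Random Structures Algorithms* 33 (2008), 1–28.

[JŁR00] S. Janson, T. Łuczak and A. Ruciński. *Random Graphs.* Wiley, 2000.

[JS26] F. Joos and Z. Smith. Fractional clique decompositions in random hypergraphs. arXiv:2609.29943, 2026.

[LL13] N. Linial and Z. Luria. An upper bound on the number of Steiner triple systems. *Random Structures Algorithms* 43 (2013), 399–406.

[MS25] G. Mahabaduge and M. Simkin. On fractional triangle decompositions of random graphs. Preprint, 2025.

[PP24] J. Park and H. T. Pham. A proof of the Kahn–Kalai conjecture. *J. Amer. Math. Soc.* 37 (2024), 235–243.

[Tra26] T. Tran. The threshold for fractional clique decompositions of random hypergraphs, via matrix scaling. arXiv:2610.00924, 2026.

[WGMM12] J. Wright, A. Ganesh, K. Min and Y. Ma. Compressive principal component pursuit. arXiv:1202.4596, 2012.

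[Yus07] R. Yuster. Combinatorial and computational aspects of graph packing and graph decomposition. *Comput. Sci. Rev.* 1 (2007), 12–26.

## Appendix A. Proof of Lemma 5.1: Counting Decompositions

We follow [LL13]. Assume that a decomposition into members of $\mathcal T$ exists, and let $X$ be a uniformly random one. Let $X_e$ be its triangle through the edge $e$, and let $d_e$ be the number of members of $\mathcal T$ through $e$.

Give the edges independent uniform labels in $[0,1]$, and reveal the $X_e$ in decreasing order of label. Put $N_e=1$ if $e$ lies in a triangle revealed before its turn. Otherwise let $N_e$ count the members of $\mathcal T$ through $e$ that are edge-disjoint from all triangles revealed so far. By the chain rule, the entropy of $X$ is at most $\sum_e\mathbb E\log N_e$.

Fix $X$ and the label $\tau$ of $e$. With probability $\tau^2$, the edge $e$ comes first among the edges of $X_e$. Condition on this. For another triangle with edges $e,e',e''$, the triangles $X_e,X_{e'},X_{e''}$ are distinct, since two edges lie in at most one triangle. That triangle is therefore counted in $N_e$ with probability $\tau^6$. Jensen's inequality gives
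$$\mathbb E\log N_e\;\le\;\int_0^1\tau^2\log(1+d_e\tau^6)\,d\tau\;=\;\tfrac13\,g(d_e).$$
The $3m$ numbers $d_e$ have average $x$, and $g$ is concave. So the entropy is at most $m\,g(x)$. Finally, integration by parts gives
$$g(x)=\log(1+x)-2+\frac{2\arctan\sqrt x}{\sqrt x}. \qquad∎$$

## Appendix B. Proof of Proposition 7.1: Approximate Packing

We use the following special case of [EGJ20, Theorem 1.2], with $\varepsilon=1/900$.

> Let $D$ be sufficiently large. Let $\mathcal H$ be a $3$-uniform hypergraph with maximum degree at most $D$, maximum codegree at most $D^{1/2}$, and at most $\exp(D^{\varepsilon^2})$ edges. Given at most $\exp(D^{\varepsilon^2})$ sets $U\subseteq E(\mathcal H)$, each of size at least $D^{3/2}$, there is a matching that contains $(1\pm D^{-\varepsilon})|U|/D$ members of each $U$.

Put $G'=L\cup(G(n,r)\setminus\Gamma)$. Let $3\kappa$ be the average of $\deg_L(x)/(nr)$ over all vertices, and set
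$$b(x)=\frac{\deg_L(x)}{nr}-\kappa .$$
Then $|b(x)|\le1/10$, and $b$ has average $2\kappa$. Select triples $xyz$ independently, with probability

- $\frac12\big(1-b(x)-b(y)-b(z)\big)$ if none of their pairs is in $\Gamma$;
- $\frac12$ if exactly one of their pairs is in $\Gamma$ and that pair is in $L$;
- $0$ otherwise.

Let $\mathcal H$ have the edges of $G'$ as its vertices and the selected triangles of $G'$ as its hyperedges. Its codegrees are at most one.

For a pair $xy$, count the vertices $z$ such that $xyz$ is selected and $xz,yz\in G'$. This is a sum of independent indicators. If $xy\in L$, its mean is $(1+o(1))nr^2/2$. If $xy\notin\Gamma$, the degree and codegree bounds on $\Gamma$ show that its mean is
$$\frac{nr^2}2\big(1-b(x)-b(y)-2\kappa+o(1)\big)+\frac r2\big(\deg_L(x)+\deg_L(y)-O(\sqrt n)\big)\;=\;(1+o(1))\frac{nr^2}2 .$$

By Chernoff's bound, the following hold with probability at least $1-1/n$. All degrees of $\mathcal H$ lie in $[(1-o(1))D,\,D]$, where $D=(1+o(1))nr^2/2$, and all degrees of $G'$ lie in $[nr/2,\,2nr]$.

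Since $D\ge\lambda^{2C_0}/3$, we have $\exp(D^{\varepsilon^2})\ge n^3$. For $x\in[n]$, let $U_x$ be the set of selected triangles of $G'$ through $x$. Then
$$|U_x|=(1+o(1))\,D\deg_{G'}(x)/2\;\ge\;D^{3/2}.$$
The quoted theorem gives a packing with $(1+o(1))\deg_{G'}(x)/2$ triangles through every vertex $x$. Its leave has maximum degree $o(nr)$. ∎
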